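# Strict inequalities for the resistance exponent in two-dimensional critical percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In critical site percolation on the triangular lattice, the effective resistance across a box of side $n$ grows like $n^{\beta_{\rm res}}$ and the chemical distance like $n^{\beta_{\rm geo}}$. Counting pivotal sites gives $\beta_{\rm res}\ge 3/4$, and following a shortest path gives $\beta_{\rm res}\le\beta_{\rm geo}$. We prove that both inequalities are strict. We also show that the conductivity vanishes faster than linearly at the critical point, and that the moments of the current are governed by a strictly decreasing family of exponents with limit $3/4$, as predicted in 1985. The proofs use an iteration over nested loops and a deterministic estimate for the splitting of current in an annulus.

## 1 Introduction

This paper concerns the electrical resistance of a planar critical percolation cluster. We show that it differs by a power of the diameter from both geometric quantities that bound it: the number of pivotal sites and the length of the shortest path.

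Consider site percolation with parameter $1/2$ on the triangular lattice, with a unit resistor on every edge whose endpoints are open. Let $H_n$ be the event that the $n\times n$ rhombus $\Lambda_n$ has an open left-right crossing. On $H_n$, let $R_n$ be the effective resistance between these two sides and $S_n$ the chemical distance between them. Đanković, Markering, Miller and Yuan [9] proved that there are exponents with
$$\mathbf E[R_n\mid H_n]=n^{\beta_{\rm res}+o(1)},\qquad \mathbf E[S_n\mid H_n]=n^{\beta_{\rm geo}+o(1)}.\tag{1.1}$$

**Theorem 1.** *One has $3/4<\beta_{\rm res}<\beta_{\rm geo}$.*

The two bounds correspond to two classical pictures of a cluster. In the picture of Skal–Shklovskii [21] and de Gennes [10], the current runs along one-dimensional links. Coniglio [7] showed that the singly connected bonds in these links have exponent $1/\nu$, here $3/4$. In the other picture loops are negligible, and resistance is comparable to distance. This is correct in high dimensions, where it underlies the proof of the Alexander–Orbach conjecture [2] by Kozma and Nachmias [15]. Theorem 1 shows that neither picture gives the exponent in the plane.

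Aizenman and Burchard [1] proved $\beta_{\rm geo}>1$. Damron, Hanson and Sosoe [8] proved $\beta_{\rm geo}<4/3$, partly motivated by random walk on critical clusters. It is the resistance which governs that walk: by [9], the incipient infinite cluster has spectral dimension $2D/(D+\beta_{\rm res})$, with $D=91/48$. The range recorded in [9], from [17], is $\beta_{\rm res}\in[3/4,4/3]$. Simulations give $\beta_{\rm res}\approx0.9826$ [12] and $\beta_{\rm geo}\approx 1.1308$ [23].

Theorem 1 places the spectral dimension strictly below $182/127$. It does not decide the Alexander–Orbach conjecture, which in this setting says $\beta_{\rm res}=91/96$. The gaps we obtain are not explicit.

The next result concerns the supercritical phase. For site percolation with parameter $p$, define the *conductivity* by $\sigma(p)=\limsup_n\mathbf E_p[1/R_n]$, where $1/R_n=0$ off $H_n$. Last and Thouless [16] observed experimentally that it rises from the threshold with zero slope. See [13, Chapter 11] and [6] for rigorous work. Counting pivotal sites gives only a linear bound.

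**Theorem 2.** *There are $\delta,C>0$ such that $\sigma(p)\le C(p-1/2)^{1+\delta}$ for all $p>1/2$.*

Returning to $p=1/2$, let $i_e\in[0,1]$ be the current through $e$ when a unit current crosses $\Lambda_n$, with $i_e=0$ off $H_n$. For $q\ge0$ put
$$M_q(n)=\mathbf E\sum_{e:\,i_e>0}i_e^q,\qquad \psi(q)=\limsup_{n\to\infty}\frac{\log M_q(n)}{\log n},$$
so that $\psi(2)=\beta_{\rm res}$. De Arcangelis, Redner and Coniglio [3] and Rammal, Tannous, Breton and Tremblay [20] predicted that the $\psi(q)$ form an infinite hierarchy decreasing to $1/\nu$. Blumenfeld and Aharony [4] made a related prediction for nonlinear resistors.

**Theorem 3.** *For each $0\le q<q'$ there is $\delta>0$ such that, for all large $n$,*
$$M_q(n)\ge n^{3/4+\delta}\qquad\text{and}\qquad M_{q'}(n)\le n^{-\delta}M_q(n).$$
*Thus $\psi$ is strictly decreasing. Moreover, $\psi(q)\to3/4$ as $q\to\infty$.*

For the lower bounds, we count the loops which the current must traverse, on all scales at once. The two strands of a loop contain smaller loops, and this yields an inequality that feeds on itself. The scheme is similar in spirit to the iteration on shortcuts in [8], though it runs in the opposite direction. This part does not use [9].

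The upper bounds come from the following estimate, proved in Section 9. It says that at most about as many edges carry a large current as there are pivotal sites.

**Theorem 4.** *For every $\epsilon>0$ there is $\delta>0$ such that, for all large $n$,*
$$\mathbf E\,\#\{e: i_e\ge n^{-\delta}\}\le n^{3/4+\epsilon}.$$

The difficulty is that resistances on a given scale are known only up to constants. A constant lost on each scale would overwhelm the small gain. We therefore follow a quantity which is exactly monotone in the scale: the current that crosses one fixed voltage level inside a box. Its growth is obtained from Moser's logarithmic estimate [18].

## 2 Outline of the proof

Steps 1–3 give the lower bounds, Steps 4–5 give Theorem 4, and Step 6 gives Theorem 2.

**Step 1. Junctions.** A junction of strength $F$ is a box in which an open path passes between two closed paths, and in which a unit flow between the closed paths has energy at least $F$.

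**Step 2. Bubbles.** Two junctions in parallel form a bubble, whose strength is smaller by a constant factor. Bubbles which are pivotal for a large box are in series, even when their scales differ (Lemma 9).

**Step 3. Iteration.** Summing over all smaller scales shows that the typical strength $f_k$ on scale $32^k$, divided by the number of pivotal sites, satisfies $f_k\ge c\sum_{j\le k-C}f_j$. Hence $f_k$ grows exponentially.

**Step 4. Splitting of the current.** Suppose an annulus has only one crossing cluster and typical resistances. Then the current crossing a voltage level in the annulus is at least a fixed fraction of the current crossing that level inside its hole (Proposition 15).

**Step 5. Large deviations.** The total current crossing a level is one. So an edge with a large current must have four arms, or atypical resistances, on nearly every scale.

**Step 6. Sprinkling.** Slightly above criticality, we cut the network by closing a few random sites. We smooth each cut using the resistance bound on a small scale, and then average over the cuts.

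## 3 Notations

We identify the sites with $\mathbb Z^2$, two sites being adjacent if they differ by $\pm\mathbf e_1$, $\pm\mathbf e_2$ or $\pm(\mathbf e_1-\mathbf e_2)$. Distances are in the sup norm. Put $B(x,r)=x+[-r,r]^2$, $B(r)=B(0,r)$ and $\Lambda_n=[0,n)^2$. Rectangles are sets of sites. A left-right crossing and a top-bottom crossing of a rectangle always share a site. The constants $c,C$ may change from line to line.

An edge is *open* if both its endpoints are. The *energy* $\mathcal E(f)$ is the sum of $(f(y)-f(z))^2$ over the open edges $\{y,z\}$ in the domain of $f$. The energy of a maximum or minimum of functions is at most the sum of their energies. Effective resistance is a metric, decreases when edges are added, and satisfies
$$|f(y)-f(z)|^2\le R_{\rm eff}(y,z)\,\mathcal E(f).\tag{3.1}$$

A *unit flow* across $\Lambda_n$ is a flow on its open edges which has no divergence off the left and right sides, and has total flux one. On $H_n$, let $G$ be the union of the open clusters of $\Lambda_n$ that meet both these sides. The *voltage* $V$ on $G$ equals $R_n$ on the left side and $0$ on the right side, and is harmonic elsewhere. Then $i_e$ is the absolute difference of $V$ along $e$, and $R_n=\sum_e i_e^2$.

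For $1\le a<b$, let $\pi_4(a,b)$ be the probability of four arms of alternating colours across the annulus between radii $a$ and $b$. Put $\Pi(a,b)=(b/a)^2\pi_4(a,b)$. Besides the Russo–Seymour–Welsh (RSW) theorem, we use these facts from [14, 19, 22].

- (A1) $\pi_4(a,b)\asymp\pi_4(a,a')\pi_4(a',b)$ for $a<a'<b$, and $\pi_4(a,2a)\ge c$.
- (A2) $\pi_4(a,b)=(a/b)^{5/4+o(1)}$ as $b/a\to\infty$, uniformly in $a$. In particular $\Pi(a,b)\ge c(b/a)^{1/2}$.
- (A3) Three arms of alternating colours cross a half-annulus of radii $a<b$ with probability at most $C(a/b)^2$.

We also need the generalized FKG inequality, in the following form.

**Lemma 5.** *Let $O,O'$ be disjoint finite sets of sites. Suppose the events $A,A'$ are both increasing in the sites of $O$ and decreasing in those of $O'$, and depend on disjoint finite sets of sites outside $O\cup O'$. Then $\mathbf P(A\cap A')\ge\mathbf P(A)\mathbf P(A')$.*

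*Proof.* Condition on the sites outside $O\cup O'$, reverse the order on $O'$, and apply the Harris inequality. The two conditional probabilities are independent. ∎

Finally, we use [9, Theorem 1.1 and Corollary 1.2], which give (1.1) and the following.

- (R) There are numbers $\rho_s=s^{\beta_{\rm res}+o(1)}$ with this property. Fix $m$ and take the cluster of $\Lambda_s$ with the $m$-th largest diameter. Equip it with its resistance metric divided by $\rho_s$, and with the embedding $y\mapsto y/s$. As $s\to\infty$ it converges in law, in the Gromov–Hausdorff sense with the embedding retained, to a compact metric space with a continuous map into the plane.

## 4 Definition of junctions

Fix $q\ge1$. The scales in this section and the next are $r_k=32^k$, $k\ge1$.

### 4.1 Wings and ports

The *left wing* of $B(x,r)$ is $x+[-2r,-r)\times[-r/2,r/2]$. The right, top and bottom wings are its images under the symmetries of the square. A *port* is an open top-bottom crossing of the left or right wing, or a closed left-right crossing of the top or bottom wing. Any path that crosses a wing from its inner end to its outer end meets every port of that wing.

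Let $\phi$ be a real function on the triangular faces, and let $|\nabla\phi(e)|$ be its absolute difference across the edge $e$. Write $\mathcal D_Q(\phi)=\sum_{e\subset Q}|\nabla\phi(e)|^q$. Call $\phi$ *adapted to* a set $U$ if it is constant on the six faces around each closed site of $U$. It then has a well-defined value on each closed path in $U$. In the application, $\phi$ will be the stream function of a flow.

**Definition 6.** The *junction* event $\mathcal J(x,r,F)$ occurs if the four wings of $B(x,r)$ have ports with the following properties.

1. The left and right ports are joined by an open path in the union of $B(x,r)$ with its left and right wings.
2. The top and bottom ports $\nu,\nu'$ satisfy $\mathcal D_{B(x,2r)}(\phi)\ge F|\phi(\nu)-\phi(\nu')|^q$ for every $\phi$ adapted to the union of $B(x,r)$ with its top and bottom wings.

This event is increasing in the left and right wings and decreasing in the top and bottom wings. It depends on no other site outside $B(x,r)$.

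Item 2 is automatic when $F=N^{-q}$, with $N$ the number of edges of $B(2r)$. By RSW there is therefore a universal $p_1>0$ such that
$$\mathbf P(\mathcal J(0,r,N^{-q}))\ge p_1\quad\text{for all scales } r.\tag{4.1}$$

### 4.2 Connections in a bubble

Let $r=r_j$ with $j\ge2$, and put $r'=r/32$ and $x^\pm=x\pm(r/2)\mathbf e_2$.

**Definition 7.** The *bubble* event $\mathcal B(x,r,F)$ consists of the following, in coordinates centred at $x$.

1. The junctions $\mathcal J(x^+,r',F)$ and $\mathcal J(x^-,r',F)$.
2. A port in each wing of $B(x,r)$.
3. An open top-bottom crossing of $[-r,-r/2]\times[-r,r]$. Open left-right crossings of $[-2r,-r/2]\times[-r/2,r/2]$ and of the two bars $[-r,-r')\times[\pm r/2-r'/2,\pm r/2+r'/2]$. The same four crossings in the rectangles reflected in the vertical axis.
4. A closed top-bottom crossing of each of the three rectangles obtained from $[-r'/2,r'/2]\times[-2r,2r]$ by removing $B(x^\pm,r')$.

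We call the two boxes $B(x^\pm,2r')$ the *cells* of the bubble.

The rectangles carrying open crossings in items 2–4 are disjoint from those carrying closed ones. They meet the cells only in wings of the matching colour. So Lemma 5 and RSW give a universal $c_1>0$ with
$$\mathbf P(\mathcal B(x,r,F))\ge c_1\mathbf P(\mathcal J(0,r',F))^2.\tag{4.2}$$
The bubble has the same monotonicity in the wings of $B(x,r)$ as a junction, and depends on no other site outside $B(x,r)$.

The left and right ports are joined by two open routes, one through each cell. Item 4 gives three closed connections: from the top port $\nu$ to the upper junction, between the two junctions, and from the lower junction to the bottom port $\nu'$. Since $|a|^q+|b|^q\ge2^{-q}|a+b|^q$, every $\phi$ adapted as in Definition 6 satisfies
$$\mathcal D_{B(x^+,2r')}(\phi)+\mathcal D_{B(x^-,2r')}(\phi)\ge2^{-q}F\,|\phi(\nu)-\phi(\nu')|^q.\tag{4.3}$$

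### 4.3 Pivotal bubbles

Let $\ell\ge32r$ be a larger scale and let $x\in B(\ell/2)$.

**Definition 8.** The event $\mathcal A(x,r,\ell)$ occurs if each wing of $B(\ell)$ has a port and, in each of the four directions, the inner end of the wing of $B(x,r)$ is joined to the outer end of the wing of $B(\ell)$. The joining path must lie in the union of these two wings and $B(\ell)\setminus B(x,2r)$. It must be open for the left and right directions, and closed for the top and bottom ones.

Kesten's separation theorem says that prescribing the landing areas of arms, and extending them along rectangles of bounded aspect ratio, costs only a constant factor [14], [19, Theorem 11 and Proposition 12]. Hence $\mathbf P(\mathcal A(x,r,\ell))\ge c\,\pi_4(r,\ell)$.

Write $b=\mathbf P(\mathcal B(x,r,F))$. Then
$$c\,b\,\pi_4(r,\ell)\le\mathbf P\big(\mathcal B(x,r,F)\cap\mathcal A(x,r,\ell)\big)\le C\,b\,\pi_4(r,\ell),\tag{4.4}$$
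with universal constants. The lower bound is Lemma 5, and the upper bound follows from independence and (A1). When this intersection occurs, we call the bubble *pivotal*.

**Lemma 9.** *The cells of two pivotal bubbles of different scales are disjoint.*

*Proof.* Let the bubbles be at $(x,r)$ and $(y,r'')$, with $r''\le r'=r/32$. Suppose $B(y,2r'')$ meets the upper cell of the first bubble; the lower cell is treated in the same way. Then $B(y,2r'')\subset Q:=B(x^+,r/4)$.

The open arms of the first bubble, with its route through the lower cell, contain an open left-right crossing of $B(\ell)$ that avoids $Q$. The first bubble also gives a closed path from the top wing of $B(\ell)$ to $Q$. The second gives a closed path from $Q$ to the bottom wing.

So $B(\ell)$ has a top-bottom crossing all of whose sites are closed or in $Q$. It cannot meet the open crossing, which is a contradiction. ∎

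## 5 Iteration

**Proposition 10.** *There are universal $p_0,c>0$ such that for every $q\ge1$ one can find $c_q>0$ and numbers*
$$F_k\ge c_q\,r_k^{\,c2^{-q}}\,\Pi(r_1,r_k),\qquad k\ge1,$$
*with $\mathbf P(\mathcal J(0,r_k,F_k))\ge p_0$.*

*Proof.* The constant $p_0\le p_1$ will be fixed below. Using (A2), choose $m\ge1$ such that
$$c_1p_0^2\,\Pi(r_j,r_k)\ge1\quad\text{whenever }k-j\ge m.\tag{5.1}$$
For $k\le m+1$, take $F_k$ from (4.1).

Now let $k\ge m+2$, put $\ell=r_k$, and suppose $F_1,\dots,F_{k-1}$ have been defined. For $2\le j\le k-m$ and $x\in5r_j\mathbb Z^2\cap B(\ell/2)$, set
$$E_{x,j}=\mathcal B(x,r_j,F_{j-1})\cap\mathcal A(x,r_j,\ell),\qquad b_j=\mathbf P(\mathcal B(0,r_j,F_{j-1})).$$
By (4.2), $b_j\ge c_1p_0^2$. Define
$$X=\sum_{j,x}F_{j-1}\mathbf 1_{E_{x,j}},\qquad \mu=\sum_jF_{j-1}\,b_j\,\Pi(r_j,\ell).$$

**Claim 1.** *If $X>0$, then $\mathcal J(0,\ell,2^{-q}X)$ occurs.*

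Fix a port in each wing of $B(\ell)$. The arms of every pivotal bubble meet these four ports, so item 1 of Definition 6 holds.

Let $\phi$ be adapted as in item 2. It takes the same value on the top port of each pivotal bubble as on the top port of $B(\ell)$, and likewise for the bottom ports. The cells of the bubbles counted by $X$ are disjoint, by Lemma 9 for different scales and by the spacing of the grid for equal scales. Summing (4.3) proves the claim.

**Claim 2.** *$\mathbf EX\asymp\mu$ and $\mathbf EX^2\le C\mu^2$, with constants independent of $p_0,m,q,k$.*

The first assertion is (4.4). For the second, consider pairs $(x,j),(y,j')$ with $j'\le j$, and write $d=\|x-y\|$.

Suppose first that $d<20r_j$. For given $(y,j')$ and $j$, there are boundedly many such $x$. These pairs therefore contribute at most $C(\sum_jF_{j-1})\,\mathbf EX$. By (5.1), $\sum_jF_{j-1}\le\mu$, so this is at most $C\mu^2$.

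Suppose next that $d\ge20r_j$. Then $E_{x,j}\cap E_{y,j'}$ implies the two bubble events, and four arms across each of
$$B(x,d/3)\setminus B(x,2r_j),\qquad B(y,d/3)\setminus B(y,2r_{j'}),\qquad B(x,\ell/2)\setminus B(x,2d).$$
The last annulus is omitted if it is empty. These events depend on disjoint sets of sites, so by (A1),
$$\mathbf P(E_{x,j}\cap E_{y,j'})\le C\,b_jb_{j'}\,\pi_4(r_j,\ell)\,\pi_4(r_{j'},d).$$
Summing over $x$, and over $y$ with $d\in[D,2D)$, gives at most $Cb_jb_{j'}\Pi(r_j,\ell)\Pi(r_{j'},D)$. By (A1) and (A2),
$$\Pi(r_{j'},D)\le C(D/\ell)^{1/2}\,\Pi(r_{j'},\ell).$$
Summing over dyadic $D\le\ell$, and then over $j,j'$ with weights $F_{j-1}F_{j'-1}$, gives $C\mu^2$. This proves the claim.

By the Paley–Zygmund inequality, there are universal $c_2,p_2>0$ with $\mathbf P(X\ge c_2\mu)\ge p_2$. Because $p_2$ does not depend on $p_0$, we may fix $p_0=\min(p_1,p_2)$. By Claim 1, the induction continues with
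$$F_k=2^{-q}c_1c_2p_0^2\sum_{j=2}^{k-m}\Pi(r_j,r_k)F_{j-1}.$$

It remains to solve this recursion. Put $f_k=F_k/\Pi(r_1,r_k)$ and $T_k=f_1+\dots+f_k$. By (A1), $f_k\ge c2^{-q}T_{k-m-1}$ for $k\ge m+2$. Hence
$$T_k\ge(1+c2^{-q})\,T_{k-m-1}.$$
Since $m$ is universal, $T_k$, and then $f_k$, is at least $c_qr_k^{c'2^{-q}}$ for a universal $c'>0$. ∎

**Proposition 11.** *For every $q\ge1$ there are $\delta,c>0$ such that, for all large $n$, the following has probability at least $c$: the event $H_n$ occurs, and every unit flow $\theta$ across $\Lambda_n$ satisfies $\sum_e|\theta_e|^q\ge n^{3/4+\delta}$.*

*Proof.* Take the largest $k$ with $8r_k\le n$, and place the event $\mathcal J(x,r_k,F_k)$ at the centre of $\Lambda_n$. Prolong each wing to the corresponding side of $\Lambda_n$. Require lengthwise crossings of these four rectangles, open on the left and right, closed on the top and bottom. By Lemma 5 and RSW, all this has probability at least $c$, and it implies $H_n$.

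A unit flow $\theta$ has no divergence at interior sites. It therefore has a stream function $\phi$ on the faces of $\Lambda_n$, with $|\nabla\phi(e)|=|\theta_e|$. No flow enters a closed site, so $\phi$ is constant along closed paths.

The top and bottom ports are joined by closed paths to the top and bottom sides. Thus $|\phi(\nu)-\phi(\nu')|$ is the flux through a cut separating the left side from the right side, which is one. Item 2 of Definition 6 gives $\sum_e|\theta_e|^q\ge F_k$. Proposition 10 and (A2) finish the proof. ∎

## 6 Proof of Theorems 1 and 3

*Proof of Theorem 1.* Proposition 11 with $q=2$, together with (1.1), gives $\beta_{\rm res}>3/4$.

For the other inequality, take $\delta$ from Theorem 4 with $\epsilon=1/8$. On $H_n$, let $\gamma$ be a shortest crossing. The voltage drops by $R_n$ along $\gamma$, and $i_e\le1$, so
$$R_n\le\sum_{e\in\gamma}i_e\le n^{-\delta}S_n+\#\{e:i_e\ge n^{-\delta}\}.$$
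Since $\mathbf P(H_n)\ge c$, this gives $\beta_{\rm res}\le\max(\beta_{\rm geo}-\delta,\,7/8)$. As $\beta_{\rm geo}\ge1$, the right side is less than $\beta_{\rm geo}$. ∎

*Proof of Theorem 3.* For $q\ge1$, the lower bound on $M_q$ is Proposition 11 applied to the current. For $q<1$, use $M_q\ge M_1$.

Choose $\epsilon>0$ with $M_q(n)\ge n^{3/4+2\epsilon}$ for large $n$, and take $\delta$ from Theorem 4. Separating the edges with $i_e\ge n^{-\delta}$ from the others gives
$$M_{q'}(n)\le n^{3/4+\epsilon}+n^{-\delta(q'-q)}M_q(n)\le\big(n^{-\epsilon}+n^{-\delta(q'-q)}\big)M_q(n).$$

Finally, for any $\epsilon>0$ and the corresponding $\delta$, the same decomposition gives $M_q(n)\le n^{3/4+\epsilon}+3n^{2-q\delta}$. Hence $\psi(q)\le3/4+\epsilon$ for large $q$. ∎

## 7 Resistance on a single scale

This section extracts from (R) the estimates used in the remaining proofs. A *tile* is a translate $Q$ of $\Lambda_s$. Call it *$K$-regular* if both of the following hold.

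1. The resistance diameters of the open clusters of $Q$ of diameter at least $s/10$ sum to at most $K\rho_s$.
2. For all $A,A'\subset Q$ at distance at least $s/10$, some $f:Q\to[0,1]$ equals $1$ on $A$, vanishes on $A'$, and has $\mathcal E(f)\le K/\rho_s$.

**Lemma 12.** *For every $\gamma>0$ there is $K$ such that, for all large $s$, a tile is $K$-regular with probability at least $1-\gamma$.*

*Proof.* By RSW and the BK inequality, the number of clusters of macroscopic diameter is tight. So there is $m$ such that, with probability at least $1-\gamma/2$, all clusters of diameter at least $s/10$ are among the $m$ largest.

The limits in (R) are compact, and their embeddings are uniformly continuous. We can therefore choose $K_1$, and then $K_2$, so that with probability at least $1-\gamma/2$ each of these $m$ clusters has three properties:

- its resistance diameter is at most $K_1\rho_s$;
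- $R_{\rm eff}(y,z)\ge\rho_s/K_1$ whenever $\|y-z\|\ge s/10$;
- it is covered by $K_2$ sets of resistance diameter at most $\rho_s/(16K_1)$.

Item 1 follows. For item 2, take $f$ constant on any open cluster that does not meet both $A$ and $A'$.

In a cluster that meets both, choose a point $y_a\in A$ in each covering set that meets $A$, and points $z_b\in A'$ in the same way. Let $f_{ab}$ be the function of least energy with $f_{ab}(y_a)=1$ and $f_{ab}(z_b)=0$. Its energy is at most $K_1/\rho_s$. By (3.1), it is at least $3/4$ on the covering set of $y_a$ and at most $1/4$ on that of $z_b$.

Thus $g=\max_a\min_bf_{ab}$ is at least $3/4$ on $A$ and at most $1/4$ on $A'$. Truncate $2g-1/2$ to $[0,1]$. Summing over the clusters, the energy is at most $4mK_1K_2^2/\rho_s$. ∎

If a $K$-regular tile contains $B(z,s/3)$, then item 2 provides a *bump at $z$*. This is a function with values in $[0,1]$ that equals $1$ on $B(z,s/10)$, vanishes off $B(z,s/4)$, and has energy at most $K/\rho_s$. The same holds within $\Lambda_n$ if the tile lies in $\Lambda_n$ and contains $B(z,s/3)\cap\Lambda_n$.

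Let ${\rm Cap}(z,r)$ be the least energy of a function equal to $1$ on $B(z,r)$ and to $0$ off $B(z,4r)$. A linear cutoff shows that ${\rm Cap}(z,r)\le C$ in every configuration.

**Lemma 13.** *For every small $\gamma>0$ and all large $r$,*
$$\mathbf P\big({\rm Cap}(0,r)>r^{-\beta_{\rm res}+5\gamma}\big)\le Ce^{-cr^\gamma}.$$

*Proof.* Put $s=\lfloor r^{1-\gamma}\rfloor$, and consider the square grid of mesh $\lfloor s/10\rfloor$. The events that the grid points have bumps are finitely dependent. By Lemma 12, their probabilities are as close to one as we like when $K$ is large.

By a Peierls argument, outside an event of probability $Ce^{-cr/s}$, some grid circuit of such points surrounds the origin in $B(3r)\setminus B(2r)$. Take the maximum of their bumps, and set it to $1$ inside the circuit. Its energy is at most $C(r/s)^2K/\rho_s$. This is enough, since $\beta_{\rm res}\le2$. ∎

## 8 Proof of Theorem 2

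Let $p=1/2+\epsilon$. Since $\sigma\le C$, we may assume $\epsilon$ is small. Couple configurations $\omega'\le\omega$ with parameters $1-p$ and $p$ by uniform labels. Call a site *marked* if it is open in $\omega$ and closed in $\omega'$. Given $\omega$, its open sites are marked independently, with probability at most $4\epsilon$.

We say that an annulus has *mixed arms* if some configuration between $\omega'$ and $\omega$ has four alternating arms across it. The correlation length $\xi=\epsilon^{-4/3+o(1)}$ has two standard properties.

- (N1) For $n\ge\xi$, $\omega'$ has an open crossing between radii $2n$ and $3n$ with probability at most $Ce^{-cn/\xi}$ [14, 19, 22].
- (N2) For $a<\xi$, mixed arms occur between radii $a$ and $\xi$ with probability at most $C\pi_4(a,\xi)$. This is the near-critical stability theorem of Garban, Pete and Schramm [5, 11].

Fix a small $\gamma>0$, and put $r=\lfloor\epsilon^{-1/10}\rfloor$ and $n=\lceil\xi\epsilon^{-\gamma}\rceil$. Energies and capacities refer to $\omega$.

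### 8.1 Reduction to an annulus

We first show that
$$\sigma(p)\le C\,\mathbf E_p{\rm Cap}(0,n).\tag{8.1}$$
In a large rhombus $\Lambda_m$, take about $m/(10n)$ vertical lines, at distance $10n$ from each other and at least $5n$ from the left and right sides. On each line place points $z$ at spacing $n$.

For each line, define a function equal to $1$ on its left, and to the maximum of the minimizers for the ${\rm Cap}(z,n)$ on its right. These functions equal $1$ on the left side of $\Lambda_m$ and $0$ on the right side, and their gradients have disjoint supports. Their average has energy at most $C(n/m)^2\sum_z{\rm Cap}(z,n)$. Dirichlet's principle gives (8.1).

### 8.2 A random cut

For $z\in r\mathbb Z^2$, let $\eta_z$ be a minimizer for ${\rm Cap}(z,r)$, with values in $[0,1]$. Let $\mathcal F$ be the event in (N1).

Off $\mathcal F$, choose an inclusion-minimal set $D$ of marked sites between radii $2n$ and $3n$ such that $\omega\setminus D$ has no open path from $B(n)$ to $\partial B(4n)$. Let $f$ be the indicator of the sites that lie in $B(n)$ or are connected to it in $\omega\setminus D$. Put
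$$Z=\{z\in r\mathbb Z^2:B(z,r/2)\cap D\ne\emptyset\},\qquad g=\max\Big(f,\ \max_{z\in Z}\eta_z\Big).$$
The function $f$ is constant along each open edge that avoids $D$, and $g=1$ at both ends of each edge that meets $D$. Hence $|\nabla g|\le\sum_{z\in Z}|\nabla\eta_z|$ on open edges.

On $\mathcal F$, let $Z$ be empty and let $g$ be the linear cutoff. Now use $\mathbf E[g\mid\omega]$ as a test function. Each edge is in the support of boundedly many $\nabla\eta_z$, so
$${\rm Cap}(0,n)\le C\sum_z\mathbf P(z\in Z\mid\omega)^2\,{\rm Cap}(z,r)+C\,\mathbf P(\mathcal F\mid\omega).\tag{8.2}$$

### 8.3 Estimation of the energy

By minimality, each $v\in D$ is pivotal in $\omega\setminus D$, so it has mixed arms to distance $n$. Thus $z\in Z$ implies two events:

- $I_z$: some marked site in $B(z,r/2)$ has mixed arms to distance $r$;
- $O_z$: there are mixed arms across $B(z,\xi)\setminus B(z,5r)$.

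Both $I_z$ and ${\rm Cap}(z,r)$ depend only on labels in $B(z,5r)$. By independence and (N2), the term of (8.2) indexed by $z$ has expectation at most
$$C\,\pi_4(r,\xi)\;\mathbf E\big[\mathbf P(I_z\mid\omega)^2\,{\rm Cap}(z,r)\big].\tag{8.3}$$

Let $Y$ count the sites of $B(z,r/2)$ that have four alternating arms to distance $r$ in $\omega$. On $I_z$, either one of these is marked, or $B(z,2r)$ contains two marked sites. So
$$\mathbf P(I_z\mid\omega)\le4\epsilon Y+C\epsilon^2r^4.$$

Since $\epsilon r^2\le1$, the law of $\omega$ in $B(z,5r)$ has bounded density with respect to critical percolation. At criticality, two sites at distance $d$ are both counted by $Y$ with probability at most $C\pi_4(1,d)\pi_4(1,r)$. Hence $\mathbf EY^2\le r^{3/2+o(1)}$.

With Lemma 13, the expectation in (8.3) is therefore at most
$$C\epsilon^2\big(r^{3/2-\beta_{\rm res}+6\gamma}+\epsilon^2r^8\big).$$
The second term is smaller than the first.

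There are at most $C(n/r)^2$ terms in (8.2), and $\Pi(r,\xi)=\epsilon^{-1+o(1)}r^{-3/4}$. Using (N1) for the last term of (8.2), we obtain for small $\epsilon$
$$\mathbf E_p{\rm Cap}(0,n)\le\epsilon^{\,1+(\beta_{\rm res}-3/4)/10-3\gamma}.$$
By Theorem 1, the exponent exceeds one when $\gamma$ is small. Together with (8.1), this proves Theorem 2. ∎

## 9 Bound on the number of large currents

We now prove Theorem 4. Fix $x\in\Lambda_n$ and integers $L\ge10$ and $s$, and write
$$A(a,b)=\{y\in\Lambda_n:as\le\|y-x\|\le bs\}.$$
Call $s$ *admissible* if $B(x,(L+3)s)$ meets at most one side of $\Lambda_n$ and, if it does meet one, $x$ is within distance $s$ of that side. A *crossing cluster* is an open cluster of $A(4,L)$ with sites at both distances $4s$ and $Ls$ from $x$.

An admissible $s$ is *$K$-good* if the following hold.

- (G1) Some $\eta:\Lambda_n\to[0,1]$ equals $1$ on $A(3,L+1)$, vanishes off $A(2,L+2)$, and has $\mathcal E(\eta)\le K/\rho_s$.
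- (G2) Any two sites in the same crossing cluster are at effective resistance at most $K\rho_s$ in the open subgraph of $A(3,L+1)$.
- (G3) If $B(x,(L+3)s)$ meets the left or right side of $\Lambda_n$, then every crossing cluster meets that side. Otherwise, there is at most one crossing cluster.

These conditions depend only on the sites of $A(1,L+3)$.

### 9.1 Probability of a good scale

**Lemma 14.** *Let $\epsilon>0$. For every sufficiently large $L$ there are $K$ and $s_0$ such that each admissible $s\ge s_0$ is $K$-good with probability at least $1-L^{-5/4+\epsilon}$.*

*Proof.* If the annulus meets no side, failure of (G3) gives four alternating arms. If it meets the top or bottom side, two crossing clusters are separated by a closed crossing. If it meets the left or right side, a crossing cluster which avoids that side has a closed crossing on each flank.

In the last two cases there are three alternating arms across a half-annulus of radii $5s$ and $(L-1)s$. By (A2) and (A3), (G3) fails with probability at most $\frac12L^{-5/4+\epsilon}$ for large $L$.

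Choose $(s/10)$-nets in $A(3,L+1)$ and in $A(4,L)$, with at most $CL^2$ points in total. For each net point $z$, choose a tile in $\Lambda_n$ containing $B(z,s/3)\cap\Lambda_n$. By Lemma 12, there is $K_0$ such that all these tiles are $K_0$-regular with probability at least $1-L^{-2}$. Assume they are, and put $K=CL^2K_0$.

The maximum of the bumps over the first net satisfies (G1).

For (G2), note that the tiles of the second net lie in $A(3,L+1)$. Each edge of a crossing cluster belongs to a cluster of one of these tiles with diameter at least $s/10$. So any two sites of the crossing cluster are joined by a chain of distinct, successively intersecting such clusters. The triangle inequality bounds their resistance by the sum of the resistance diameters, which is at most $K\rho_s$. ∎

### 9.2 Splitting of the current

Work on $H_n$. Fix $t\in(0,R_n)$ that is not a value of $V$. Let $Z_t$ be the set of edges of $G$ along which $V$ passes through $t$. Each of them carries current from $\{V>t\}$ to $\{V<t\}$, so
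$$\sum_{e\in Z_t}i_e=1.\tag{9.1}$$
Let $J(s)$ be the sum of $i_e$ over the edges of $Z_t$ contained in $B(x,s)$. This is nondecreasing in $s$.

**Proposition 15.** *If $s$ is $K$-good, then $J((L+4)s)\ge(1+\kappa)J(s)$, where $\kappa=e^{-3K}/4$.*

*Proof.* We may assume $J(s)>0$. Exchanging the roles of the two sides if necessary, we may also assume that $B(x,(L+3)s)$ does not meet the right side.

Regard each edge of $G$ as a unit interval, and extend $V$ and $\eta$ linearly along edges. For $e\in Z_t$, let $z_e$ be its point with $V=t$. Put $u=(t-V)_+$. This function vanishes near the left side, and is harmonic where it is positive, except on the right side.

Integration by parts along the edges gives
$$\int_Gu'g'=-\sum_{e\in Z_t}i_e\,g(z_e)\tag{9.2}$$
for every continuous, piecewise smooth $g$ that vanishes on the right side. Norms below are in $L^2(G)$.

*A site with low voltage.* Let $\zeta=1-\eta$ on $B(x,3s)$ and $\zeta=0$ elsewhere. Then $\zeta=1$ on $B(x,s)$ and $\|\zeta'\|^2\le K/\rho_s$. Let $h$ be the maximum of $u$ on $G\cap B(x,3s)$.

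Take $g=\zeta^2u$ in (9.2). The right side vanishes, so $\|\zeta u'\|\le2\|u\zeta'\|\le2h\|\zeta'\|$. Next take $g=\zeta^2$. This gives
$$J(s)\le2\|\zeta'\|\,\|\zeta u'\|\le4hK/\rho_s.\tag{9.3}$$

*A bypass.* By the maximum principle, each site $y\in G$ is joined to the right side by an open path on which $V\le V(y)$. It is also joined to the left side by one on which $V\ge V(y)$.

Apply the first statement at a site where $h$ is attained. This gives a crossing cluster containing a site $y_1$ with $u(y_1)\ge h$.

The same cluster contains a site $y_2$ with $u(y_2)=0$. If $B(x,(L+3)s)$ meets the left side, this is immediate from (G3). Otherwise, $J(s)>0$ provides a site of $B(x,s)$ with $V>t$. Its path to the left side crosses $A(4,L)$ with $V>t$, and by (G3) it does so within the same crossing cluster.

*The current through the bypass.* Put $J'=\sum_{e\in Z_t}i_e\,\eta(z_e)^2$. The crossing cluster contains an edge of $Z_t$, so $J'>0$. The edges that contribute to $J'$ lie in $B(x,(L+4)s)$ but not in $B(x,s)$, so
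$$J((L+4)s)\ge J(s)+J'.\tag{9.4}$$

Set $a=J'\rho_s/K$ and $w=\log(a+u)$. Taking $g=\eta^2/(a+u)$ in (9.2) gives
$$\|\eta w'\|^2=2\int_G\eta\eta'w'+\frac{J'}a\le\frac12\|\eta w'\|^2+2\|\eta'\|^2+\frac{J'}a.$$
Hence $\|\eta w'\|^2\le6K/\rho_s$.

Since $\eta=1$ on $A(3,L+1)$, the restriction of $w$ to the sites of $G$ in this set has energy at most $6K/\rho_s$. By (3.1) and (G2),
$$\log(1+h/a)\le w(y_1)-w(y_2)\le\sqrt6\,K.$$
By (9.3), $h/a\ge J(s)/(4J')$. Therefore $J'\ge\kappa J(s)$, and (9.4) completes the proof. ∎

### 9.3 Proof of Theorem 4

Fix a small $\epsilon>0$. Take $L$ so large that Lemma 14 applies and
$$2L^{(-5/4+\epsilon)(1-\epsilon)}\le(L+4)^{-5/4+4\epsilon}.\tag{9.5}$$
Let $K$ and $s_0$ be as in that lemma, and put $s_k=s_0(L+4)^k$.

Let $e$ be an edge with endpoint $x$. Let $d(x)$ be the larger of the distances from $x$ to the nearest vertical side and to the nearest horizontal side of $\Lambda_n$. A box about $x$ of radius less than $d(x)$ meets at most one side. So all but at most one of the scales $s_k$ with $(L+3)s_k<d(x)$ are admissible.

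The number $m$ of these admissible scales satisfies
$$m\ge\frac{\log d(x)}{\log(L+4)}-C.$$
They are good independently of one another, because their annuli are disjoint. By Lemma 14 and (9.5), the probability that fewer than $\epsilon m$ of them are good is at most
$$2^mL^{(-5/4+\epsilon)(1-\epsilon)m}\le C\,d(x)^{-5/4+4\epsilon}.\tag{9.6}$$

Suppose that at least $\epsilon m$ of them are good and that $i_e>0$. Choose $t$ so that $e\in Z_t$. Then $J(s_0)\ge i_e$, so Proposition 15 and (9.1) give
$$i_e\le(1+\kappa)^{-\epsilon m}.$$
If $d(x)\ge n^{1/4}$ and $n$ is large, this is less than $n^{-\delta}$, for some $\delta>0$ depending only on $\epsilon$.

At most $C(d+1)$ sites have $d(x)=d$. Summing (9.6), we obtain
$$\mathbf E\,\#\{e:i_e\ge n^{-\delta}\}\le Cn^{1/2}+C\sum_{d\le n}d^{-1/4+4\epsilon}\le Cn^{3/4+4\epsilon}.$$
Since $\epsilon$ is arbitrary, Theorem 4 follows. ∎
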